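\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{predl}{Proposition}[section]
\newtheorem{rem}{Remark}
\newcommand{\mC}{\mathbb C}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mP}{\mathbb P}
\newcommand{\mD}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\vth}{\vartheta}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\bfe}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\head}[1]{\medskip\noindent\underline{\bf #1}}
\newcommand{\pf}{\noindent\underline{\em Proof}: }
\newcommand{\eop}{\ $\blacksquare$\medskip}

\begin{document}

\begin{center}
{\LARGE Quantum phase spaces of elliptic algebras:}\\[3mm]
{\LARGE primitive ideals of Sklyanin algebras in all dimensions}
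\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the graded prime ideals and the primitive ideals of the Sklyanin algebra $Q_n(E,\eta)$, the quadratic algebra defined by the Baxter--Belavin ${\rm GL}_n$ $R$-matrix. The classification holds for every $n\geq3$, every complex elliptic curve $E$ and every $\eta$ of infinite order. First, we show that the primes on which the Casimir elements vanish form a single chain, which quantizes the secant varieties of $E$. Then we prove that for odd $n$ all other central reductions are simple. For even $n$ the exceptions form four discrete series, with Goldie ranks $1,2,3,\ldots$. They generalize the finite-dimensional representations of the quantum Euler top. Finally, we deduce the Dixmier--Moeglin equivalence.
\end{abstract}

{\small\tableofcontents}

\section{Introduction and summary}

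Elliptic integrable systems with noncommuting coordinates go back to Sklyanin \cite{Skl}. His algebra with four generators and six quadratic relations quantizes the quadratic Poisson structure of the Euler top. Levin, Olshanetsky and Zotov \cite{LOZ} used the Baxter--Belavin $R$-matrix to construct elliptic tops with variables in an associative algebra, and they pointed to $R$-matrix quantization as a next step.

Any such quantization raises the question of phase spaces. A classical top moves on a symplectic leaf. The observables of an irreducible quantum system form the quotient of the algebra by a {\em primitive ideal}, i.e.\ by the annihilator of a simple module. For semisimple Lie algebras the description of these ideals is the theory of Duflo and Joseph. Here we describe them for the Sklyanin algebras $Q_n(E,\eta)$ of Odesskii and Feigin \cite{OF}. The relations of $Q_n$ are the image of the Baxter--Belavin ${\rm GL}_n$ $R$-matrix at a point where it degenerates \cite{CKS2}. The Euler top corresponds to $n=4$.

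\head{Sklyanin algebra with $n$ generators.}
Let $E=\mC/\Lambda$ and $n\geq3$. Throughout the paper {\em $\eta\in\mC$ has infinite order in $E$}, and $\hbar=n\eta$. Let $\Theta_n(\ell)$ be the space of theta functions of order $n$ and class $\ell$ (see the Appendix). Put
$$A_d(\ell)=S^d\,\Theta_n(\ell+(d-1)\hbar)\,,$$
a space of symmetric functions of $x_1,\ldots,x_d$. The shuffle product
\begin{equation}\label{sh}
F*G=\sum_{|I|=d}F(x_I)\,G(x_{I^c})\prod_{i\in I,\ j\notin I}\frac{\vth(x_i-x_j-\hbar)}{\vth(x_i-x_j)}
\end{equation}
is associative and maps $A_d(\ell)\otimes A_e(\ell+2d\hbar)$ to $A_{d+e}(\ell)$. In the functional realization \cite[\S2]{Od},
\begin{equation}\label{Q}
A=Q_n(E,\eta)=\bigoplus_{d\geq0}A_d(\ell)\,,\qquad FG=F*G(\,\cdot-2d\eta)\quad\hbox{for }\deg F=d\,.
\end{equation}
Up to isomorphism $A$ does not depend on $\ell$. It is a noetherian domain with Hilbert series $(1-t)^{-n}$ \cite{TV}.

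\head{Secant ideals and Casimir elements.}
A {\em string} is a sequence $[p]_b=(p,p+\hbar,\ldots,p+(b-1)\hbar)$. Let $P_s\subset A$ be spanned by the homogeneous elements that vanish whenever their arguments form a union of at most $s$ strings. Thus $P_0=A_{>0}$. The ideal $P_s$ is the quantum analogue of the ideal of the $s$-th secant variety of $E\subset\mP^{n-1}$. The component of degree $k$ of $P_{k-1}$ is
\begin{equation}\label{Gam}
\Gamma_k=\{h\,\Pi_k\}\,,\qquad \Pi_k=\prod_{i\neq j}\vth(x_i-x_j-\hbar)\,.
\end{equation}
Here $h$ is any symmetric entire function that has order $n-2k+2$ and class $\ell+(k-1)\hbar-2(x_2+\ldots+x_k)$ in $x_1$.

For $n=2r$ the space $\Gamma_r$ is two-dimensional and central. With the normalization $\ell=(1-r)\hbar$ its lines are spanned by
\begin{equation}\label{Cas}
C_z=\vth(x_1+\ldots+x_r-z)\,\vth(x_1+\ldots+x_r+z)\,\Pi_r\,,\qquad z\in E/\pm\,.
\end{equation}

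\head{Known results.}
The case $n=3$ is due to Artin, Tate and Van den Bergh \cite{ATV}. For $n=4$ the finite-dimensional representations were constructed by Sklyanin \cite{Skl}. The modules and central quotients were then analysed by Levasseur and Smith \cite{LS}, Smith and Staniszkis \cite{SS}, and Van den Bergh \cite{VdB}.

For general $n$, Odesskii and Feigin found the functional realization, the Casimir elements and the realization by difference operators. They also described the symplectic leaves of the classical limit and attached modules to them \cite{OF,FO,Od}. Homological properties and linear modules were studied in \cite{TV,St}. As far as we know, the prime or primitive ideals have not been classified for any $n\geq5$. The introduction of \cite{CKS1} describes the representation theory in that range as mostly unknown.

\head{Purpose of paper:}

\medskip
{\bf 1. Ideals over secant varieties.}
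\begin{theorem}\label{T1}
Let $1\leq s<n/2$. Then $A/P_s$ is a domain of Gelfand--Kirillov dimension $2s$. If $n\geq2s+2$, then $P_s=\Gamma_{s+1}A$. Every ideal that strictly contains $P_s$, graded or not, contains a power of $P_{s-1}$.
\end{theorem}

{\bf 2. Graded prime ideals.}
\begin{theorem}\label{T2}
Let $n=2r-1$. Then $P_{r-1}=\Delta A$ for a central element $\Delta$ of degree $n$. The graded prime ideals of $A$ are exactly
$$0\subset P_{r-1}\subset\ldots\subset P_1\subset P_0\,.$$
\end{theorem}

\begin{theorem}\label{T3}
Let $n=2r$. The graded prime ideals of $A$ are exactly:
\begin{itemize}
\item $0$ and $P_0,\ldots,P_{r-1}$;
\item $C_zA$, for $z\in E/\pm$;
\item one further ideal $J_z\supset C_zA$ for each $z\in E/\pm$ with $2z=\pm k\hbar$, $k=1,2,\ldots$
\end{itemize}
The algebra $A/J_z$ has Gelfand--Kirillov dimension $n-3$ and Goldie rank $k$.
\end{theorem}

{\bf 3. Primitive ideals.} Let $Z=\mC[\Delta]$ for odd $n$. For $n=2r$ let $Z$ be the polynomial ring in two variables generated by $\Gamma_r$.
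\begin{theorem}\label{T4}
The primitive ideals of $A$ are exactly:
\begin{itemize}
\item $P_s$, for $0\leq s<n/2$;
\item $\mathfrak mA$, for the maximal ideals $\mathfrak m\neq Z_{>0}$ of $Z$;
\item for even $n$ and each $J_z$, one orbit of maximal ideals containing $J_z$ under the rescaling action of $\mC^*$. Their quotients have Gelfand--Kirillov dimension $n-4$.
\end{itemize}
The algebra $A/\mathfrak mA$ is a domain. It fails to be simple exactly when $n$ is even and $\mathfrak m$ contains some $C_z$ with $2z=\pm k\hbar$, $k\geq1$. Primitive, rational and locally closed primes of $A$ coincide (the Dixmier--Moeglin equivalence).
\end{theorem}

This list follows the list of symplectic leaves in \cite{FO,Od}. The one difference is that each of the four special families of leaves of dimension $n-4$ has a quantization for every $k\geq1$. For $n=4$ these are Sklyanin's representations of dimension $k$.

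\begin{rem}
{\rm The proof adapts several known ideas. Proposition \ref{bim} is the Kempf--Weyman construction of the Eagon--Northcott complexes \cite{We}, applied to the linear modules of \cite{TV,St}. Isolating one term of a difference operator is standard for Galois orders \cite{FOv}. The Morita contexts of Section \ref{even} are modelled on the translation principles for ${\rm sl}_2$ \cite{Sta} and for $Q_4$ \cite{VdB}. For the commutative analogue of $P_s=\Gamma_{s+1}A$ see \cite{BH}.}
\end{rem}

\begin{rem}
{\rm We do not treat $\eta$ of finite order. Nor do we treat the algebras $Q_{n,k}$ with $k>1$, which include the algebras of the relativistic ${\rm GL}_N$ tops with $N>2$.}
\end{rem}

The published results used in the proofs are stated in the Appendix as (A1)--(A5).

\section{Linear modules and difference operators}

The spaces $A_d(\ell+2i\hbar)$, $i\in\mZ$, form a $\mZ$-algebra under $*$. We call it the {\em chain}, and we call $i$ the {\em position}. Translation by $2\eta$ identifies neighbouring positions. Hence right modules over the chain are graded right $A$-modules, and a graded ideal of $A$ gives an ideal of the chain.

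Let $A^{[m]}$ be the chain built from theta functions of order $m\geq1$ with the same $\hbar$. For $1\leq r<n$ and $0\neq q\in\Theta_r(z)$ there is an embedding of chains
$$\iota_q:\ A^{[n-r]}_d(\ell-z)\to A_d(\ell)\,,\qquad F\mapsto F\prod_i q(x_i)\,.$$
Put $M(q)=\mC\otimes_{A^{[n-r]}}A$.

\begin{predl}\label{lin}
{\rm(a)} For every $n\geq1$ the chain $A^{[n]}$ is generated in degree one. Its trivial module has a free resolution whose $k$-th term has $\binom nk$ generators, all of degree $k$.

{\rm(b)} $A$ is a free left module over $\iota_qA^{[n-r]}$, and $M(q)$ has Hilbert series $(1-t)^{-r}$.

{\rm(c)} Let $n\geq3$. A nonzero homomorphism between shifts of two modules $M(q)$, $M(q')$ with the same $r$ is injective.
\end{predl}

\pf When $F*G$ is evaluated on a union of strings with distinct points, a term of (\ref{sh}) survives only if $F$ receives an initial segment of each string. In particular, for $f$ of degree one,
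\begin{equation}\label{str}
(f*G)([p]_d)=\frac{\vth(d\hbar)}{\vth(\hbar)}\,f(p)\,G([p+\hbar]_{d-1})\,.
\end{equation}
So at each position there is a product $y_b$ of $b$ elements of degree one with $y_b([p]_b)=1$. This proves (a) for $n=1$, where all components are one-dimensional.

Let $n\geq2$, $q=\vth(x-p)$ and $A'=A^{[n-1]}$. Let $\Phi_b\subset A_d$ consist of the functions that vanish when $b+1$ of their arguments form $[p]_{b+1}$. Then $\Phi_{-1}=0$ and $\Phi_d=A_d$. For $F\in\Phi_b$ we have
$$F([p]_b,w)=F_b(w)\prod_j\vth(w_j-p-b\hbar)\,,\qquad F_b\in A'_{d-b}\,,$$
and $F\mapsto F_b$ has kernel $\Phi_{b-1}$. If $F=\iota_q(G)*y_b$, a string starting at $p$ must go entirely to $y_b$. Hence $F\in\Phi_b$, and the product in (\ref{sh}) telescopes to give $F_b=G$. Therefore
\begin{equation}\label{free}
A_d=\bigoplus_{b=0}^d\iota_q(A'_{d-b})*y_b\,.
\end{equation}
Iterating (\ref{free}) gives (b) and generation in degree one.

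By induction on $n$ and freeness, $M=M(\vth(x-p))$ has a linear resolution with ranks $\binom{n-1}k$. The quotient map $A\to M$ is evaluation at $[p]_d$. By (\ref{str}), $M_{>0}$ is a shift of $M(\vth(x-p-\hbar))$. The mapping cone for $M_{>0}\to M$ is the resolution required in (a).

By (a) and (b), $M(q)$ has projective dimension at most $n-r$, dimension $r$ and multiplicity one. By (A3) each nonzero submodule has dimension $r$, so each proper quotient has smaller dimension. This proves (c).\eop

\paragraph{Difference operators.}
Let $u\in\mC^r$ with $1\leq r<n$. Write $\delta_i$ for the unit vectors and $\one=(1,\ldots,1)$. Let $T_i$ be the shift $u\mapsto u+\hbar\delta_i$, and $T=T_1\cdots T_r$. Let $[u]_\al$ be the union of the strings $[u_i]_{\al_i}$. Following Odesskii and Feigin, for $F\in A_d$ put
\begin{equation}\label{rho}
\rho(F)=\sum_{\al\geq0,\ |\al|=d}c_\al F([u]_\al)\,T^\al\,,\qquad
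c_\al=\vth(-\hbar)^{|\al|}\prod_{i,j=1}^r\ \prod_{k=0}^{\al_i-1}\frac1{\vth(u_i-u_j+(k-\al_j)\hbar)}\,.
\end{equation}
In particular,
\begin{equation}\label{XY}
\rho(f)=X_f=\sum_i\frac{f(u_i)}{\prod_{j\neq i}\vth(u_i-u_j)}\,T_i\,,\qquad
\rho(h\Pi_k)=Y_h=\sum_{|I|=k}\frac{h(u_I)}{\prod_{i\in I,j\notin I}\vth(u_i-u_j)}\prod_{i\in I}T_i\,.
\end{equation}
We use the notation $X_f$, $Y_h$ for arbitrary $f$ and symmetric $h$. Put $q_u(x)=\prod_i\vth(x-u_i)$.

\begin{predl}\label{bos}
{\rm(a)} $\rho(F*G)=\rho(F)\rho(G)$.

{\rm(b)} If $u_i-u_j\notin\mZ\hbar+\Lambda$ for $i\neq j$, the values $F([u]_\al)$ with $|\al|=d$ are coordinates on $M(q_u)_d$.

{\rm(c)} Let $D$ be a difference operator whose coefficient of $T^\al$ is nonzero at such a point $u$, all its coefficients being regular there. For each $i$ there is $f\in\Theta_n(\ell)$ such that the coefficient of $T^{\al+\delta_i}$ in $DX_f$ is nonzero at $u$.
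\end{predl}

\pf (a) It suffices to take $G=f$ of degree one. Put $\beta=\al-\delta_i$ and $x=u_i+\beta_i\hbar$. The term of $(F*f)([u]_\al)$ in which $f$ receives $x$ equals
$$F([u]_\beta)\,f(x)\,\frac{\vth(\al_i\hbar)}{\vth(\hbar)}\prod_{j\neq i}\frac{\vth(u_j-u_i-\al_i\hbar)}{\vth(u_j-u_i+(\al_j-\al_i)\hbar)}\,.$$
Multiplication by $c_\al$ turns it into $c_\beta F([u]_\beta)f(x)/\prod_{j\neq i}\vth(x-u_j-\al_j\hbar)$. This is the corresponding term of $\rho(F)X_f$.

(b) If $q_u$ divides $f$, then $X_f$ vanishes at $u$. So the values factor through $M(q_u)$. Apply a linear relation between them to $f*G$. The numbers $f(u_1),\ldots,f(u_r)$ are independent, so we get a relation of degree $d-1$ at each point $u+\hbar\delta_i$. By induction the relation is trivial. The number of values equals $\dim M(q_u)_d$.

(c) The coefficient is a nontrivial linear combination of values of $f$ at $r<n$ distinct points of $E$.\eop

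Let $S$ be the shift $u\mapsto u-2\eta\one$. Regard $e_i=T_iS$ as free generators of an abelian group, and put $\bfe=e_1\cdots e_r$. Then $\hat\rho(F)=\rho(F)S^{\deg F}$ is a homomorphism from the graded algebra $A$ to the skew Laurent ring in the $e_i$ over the meromorphic functions. This ring is a domain and $\ker\hat\rho=P_r$. Hence $A/P_r$ is a domain.

\section{Translation bimodules}\label{trans}

In this section $r\geq2$ and $n\geq2r-1$. We restrict coefficients of operators to the hyperplanes $H_z=\{\sum u_i=z\}$. Let $\mP\cong\mP^{r-1}$ be the space of lines in $\Theta_r(z)$. The map $u\mapsto q_u$ sends $H_z$ onto $\mP$. Linear forms on $\Theta_r(z)$ give an $r$-dimensional space $U$ of functions on $H_z$, spanned by
$$s_p(u)=q_u(p)=\prod_i\vth(p-u_i)\,.$$
So $U^a=H^0(\mP,\cO(a))$.

A {\em label} is a pair $(z,\ell)$. We read words in the letters $V,U,T$ from left to right, starting at a given label. At the label $(z,\ell)$ the letter $V$ means $\{X_f:f\in\Theta_n(\ell)\}$. The letters move the label $(z,\ell)$ as follows:
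$$V:\ (z+\hbar,\ \ell+2\hbar)\,,\qquad U:\ (z,\ \ell-\hbar)\,,\qquad T:\ (z+r\hbar,\ \ell+n\hbar)\,.$$
A word stands for the span of the corresponding products. We claim that
\begin{equation}\label{comm}
TU=UT\,,\qquad TV=VT\,,\qquad UV=VU\,.
\end{equation}
The first two equalities are clear. For the third, start from the identity
\begin{equation}\label{ex}
X_{f\,\vth(p-\cdot)}\;s_p=s_p\;X_{f\,\vth(p-\hbar-\cdot)}\,,
\end{equation}
and combine it with the following fact.

\smallskip
$(\ast)$ {\em Fix $c$. The tensors $f\otimes s_p$ with $f(p-c)=0$ span $\Theta_m(\ell)\otimes U$ if $m>r$, or if $m=r$ and $\ell+rc-z\notin\Lambda$.}
\smallskip

Indeed, a functional that kills these tensors is a linear map $\phi:\Theta_m(\ell)\to\Theta_r(z)$ such that $\phi(f)(x)/f(x-c)$ is entire whenever $f$ has simple zeros. This quotient is a section of a line bundle without nonzero sections, so $\phi=0$.

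By Proposition \ref{lin}, the spaces $M(q)_d$ form a vector bundle $\cM_d[z,\ell]$ on $\mP$. Inducing the resolution of the trivial $A^{[n-r]}$-module through $\iota_q$ gives a resolution whose differentials are linear in $q$:
\begin{equation}\label{res}
\ldots\to\cO(-k)\otimes K_k\otimes A_{d-k}\to\ldots\to\cO\otimes A_d\to\cM_d\to0\,,\qquad\dim K_k=\binom{n-r}k\,.
\end{equation}
For $a\in\mZ$ we define, at the label $(z,\ell)$,
$$\cC_{a,d}=H^0\big(\mP,\ \cM_d[z,\ell-a\hbar]\otimes\cO(a)\big)\,,\qquad\cC_a=\bigoplus_d\cC_{a,d}\,.$$
By Proposition \ref{bos}(b), $\cC_{a,d}$ is a space of difference operators on $H_z$. We let it move the label as $U^aV^d$ does.

\begin{predl}\label{bim}
{\rm(a)} For $a\geq0$ we have $\cC_{a,d}=U^aV^d$. The kernel $I_z$ of $\rho:A\to\cC_0$ is generated in degree $r$ as a right ideal. It is zero if $n=2r-1$.

{\rm(b)} The right module $\cC_{-1}$ is generated by $\cC_{-1,r-1}$, which has dimension $\binom{n-r}{r-1}$.

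{\rm(c)} For $k\geq0$, an operator $D$ lies in $\cC_a$ if and only if $U^kD\subset\cC_{a+k}$. Moreover $\cC_a\cC_b\subset\cC_{a+b}$.

{\rm(d)} For $a\geq-1$ the Hilbert series of $\cC_a$ is
\begin{equation}\label{hilb}
\mathcal H_a(t)=\sum_{i=0}^{r-1}\binom{n-r}i\binom{a-n+2r-1}{r-1-i}\frac1{(1-t)^{r+i}}\,,
\end{equation}
where binomial coefficients are polynomials in the upper argument.
\end{predl}

\pf Twist (\ref{res}) by $\cO(a)$. The hypercohomology spectral sequence consists of right $A$-modules and has two rows:
$$E_1^{-k,j}=H^j(\cO(a-k))\otimes K_k\otimes A(-k)\,,\qquad j=0,\ r-1\,.$$
The upper row requires $k\geq a+r$, so it lies in total degrees at most $-1-a$.

For $a\geq0$ it follows that $U^a\otimes A\to\cC_a$ is onto. For $a=0$ its kernel is a quotient of $K_r\otimes A(-r)$. For $a=-1$ only the upper row is present, and $\cC_{-1}$ is the quotient of $K_{r-1}\otimes A(1-r)$ by relations of degree $r$. This proves (a) and (b).

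There is no higher cohomology for $a\geq-1$. So $\mathcal H_a=(1-t)^{-n}\chi\big(\cO(a)(1-t\xi)^{n-r}\big)$, where $\xi=[\cO(-1)]$. Writing $1-t\xi=(1-\xi)+(1-t)\xi$ gives (d).

The first claim of (c) holds because $U^k$ has no base points. For the second, take $k$ large. Then (a) and (\ref{comm}) give
$U^k\cC_{a,d}\,\cC_{b,e}\subset V^dU^{k+a}\cC_{b,e}\subset U^{k+a+b}V^{d+e}$.\eop

\paragraph{Contraction.}
For $y=(y_1,\ldots,y_{r-1})$ put $\sigma=\sum y_l$ and
$$w_p^\mu(y)=\vth(\sigma+p-\mu)\prod_l\vth(y_l-p)\,.$$
Suppose that $K(x;y)=\sum_jf_j(x)h_j(y)$ has the form $g(x;y)\,w^\mu_{x+\hbar}(y)$, with $g$ entire and symmetric in $y$. Then for every function $s$
\begin{equation}\label{contr}
\sum_jX_{f_j}\,s\,Y_{h_j}=\vth(z+\hbar-\mu)\sum_i\frac{g\big(u_i;(u_l)_{l\neq i}\big)\,s(u+\hbar\delta_i)}{\prod_{l\neq i}\vth(u_i-u_l)}\ T\,,\qquad z=\sum u_i\,.
\end{equation}
Indeed, the term with $T_iTT_{i'}^{-1}$, $i'\neq i$, contains $K$ with $x=u_i$ and one $y_l$ equal to $u_i+\hbar$, so it vanishes. For $i'=i$ the product in $w^\mu_{x+\hbar}$ cancels the denominator of $Y_{h_j}$. The identity holds on all of $\mC^r$.

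For $s\in U^d$ on $H_{z+\hbar}$, consider the space of functions on $H_z$
$$\partial s=\{X_g(s):\ g\in\Theta_r(z+d\hbar)\}\,.$$
Here $X_g(s)$ is the result of applying $X_g$ to $s$. The space $\partial s$ plays the role of the span of the partial derivatives of $s$.

\begin{predl}\label{der}
Let $0\neq s\in U^d$ with $d\geq1$. Then $0\neq\partial s\subset U^{d-1}$ and $U\,\partial s\subset\partial(Us)$. Moreover,
\begin{equation}\label{step}
U^{n-2r+1}\,(\partial s)\,T\subset V\,s\,V^{r-1}\,,
\end{equation}
and the left side is spanned by expressions {\rm(\ref{contr})}.
\end{predl}

\pf The products $s_{p_1}\cdots s_{p_d}$ with $p_k$ distinct in $E$ span $U^d$. For such a product apply the residue theorem to the elliptic function
$$\frac{g(x)}{q_u(x)}\prod_k\frac{\vth(p_k-\hbar-x)}{\vth(p_k-x)}\,.$$
It expresses $X_g(s_{p_1}\cdots s_{p_d})$ as a combination, with constant coefficients, of the products with one factor omitted. Hence $\partial s\subset U^{d-1}$.

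Since $d\hbar\notin\Lambda$, the values $g(u_1),\ldots,g(u_r)$ are independent for generic $u\in H_z$. Hence $\partial s\neq0$. The inclusion $U\partial s\subset\partial(Us)$ follows from (\ref{ex}) and $(\ast)$, because $(d+r)\hbar\notin\Lambda$.

For (\ref{step}) put $b=n-2r+1$ and $v(x)=\prod_{k=1}^b\vth(p_k-x)$. Choose $g_1\in\Theta_{r-1}(\nu)$ and set
$$K=g_1(x)\,\vth(\sigma-\nu+d\hbar)\,v(x)\prod_lv(y_l)\cdot w^\mu_{x+\hbar}(y)\,,\qquad\mu=\ell+r\hbar-\nu-\sum p_k\,.$$
In $x$ this function has order $n$ and class $\ell$. In $y_1$ it has order $n-2r+4$ and class $\ell+(r-d)\hbar-2(\sigma-y_1)$. So we may take $f_j\in\Theta_n(\ell)$ and $h_j\Pi_{r-1}\in A_{r-1}(\ell+(2-d)\hbar)$, as the word $VsV^{r-1}$ requires. The right side of (\ref{contr}) is then
$$\vth(z+\hbar-\mu)\,s_{p_1}\cdots s_{p_b}\,X_g(s)\,T\,,\qquad g(x)=g_1(x)\,\vth(z+d\hbar-\nu-x)\,.$$
The first factor is nonzero for generic $\nu$, and the resulting $g$ span $\Theta_r(z+d\hbar)$.\eop

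Taking $d=1$ in (\ref{step}) and using Proposition \ref{bim}(c), we get $T\in\cC_{2r-n,r}$.

\begin{predl}\label{div}
Let $G\in\cC_{a,e}$ with $2e-a=n$. Assume that $X_fG=GX_{f(\cdot-\hbar)}$ along the chain, and that $G$ vanishes nowhere as a section on $\mP$. Let $D$ be an operator with meromorphic coefficients and nonnegative exponents. If $DG\in\cC_{b,d}$, then $D\in\cC_{b-a,d-e}$.

The assumptions hold for $G=T$.
\end{predl}

\pf We have $\rho(F)G=G\rho(F(\cdot-\hbar))$. So $D\mapsto DG$ is a map of vector bundles $\cM_{d-e}\to\cM_d(a)$, with the appropriate labels. On the fibres at $q$ it is a homomorphism between modules of the type $M(q)$, after translation by $\hbar$. It sends the generator to the value of $G$, which is nonzero. By Proposition \ref{lin}(c) it is injective. Its image is therefore a subbundle, and a section that lies in a subbundle generically lies in it everywhere.

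It remains to show that $T$ does not vanish at a given $q$. Choose representatives $u_i^0$ of the zeros of $q$ so that $u^0_i-u^0_j\in\mZ\hbar$ whenever $u^0_i-u^0_j\in\mZ\hbar+\Lambda$. This may change $z$ by a period. That only multiplies the operator representing our section by a nowhere vanishing exponential.

In $X_f(\psi)$ with $\psi$ symmetric, the poles along $u_i=u_j$ cancel. By induction on the degree, the function $\rho(F)(1)$ is holomorphic at all points of $u^0+\hbar\mZ^r$. If $T$ vanished at $q$, then near $u^0$ we would have $T=\sum\phi_k\,\rho(F_k)$ with $\phi_k(u^0)=0$. Applying this to the function $1$ at $u^0$ gives $1=0$.\eop

\begin{predl}\label{key}
Let $J$ be an ideal of the chain. At position $i$ restrict $\rho(J)$ to $H_{z+i\hbar}$, and suppose that the result is nonzero for some $i$. Then at some position
$$U^cT^m\subset U^a\rho(J)\,U^b\,,\qquad c=a+b+(n-2r)m\,,$$
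for some $a,b,c,m\geq0$. If $n=2r-1$, one can take $c=0$.
\end{predl}

\pf {\em Isolation.} By Proposition \ref{bos}(c), some $D\in\rho(J)$ has a nonzero coefficient at a power $T^m$. For each exponent $\al$ of $D$ let $\mathcal G_\al$ be the image of $u\mapsto(q_u,q_{u+\hbar\al})$ in the product of the two projective spaces. It is an irreducible subvariety of dimension $r-1$.

If $\mathcal G_\al=\mathcal G_{m\one}$, then a fixed permutation carries $u+m\hbar\one$ to $u+\hbar\al$ modulo periods, for all $u$. Differentiating shows that the permutation is trivial, so $\al=m\one$. Hence some bihomogeneous form vanishes on the other $\mathcal G_\al$ but not on $\mathcal G_{m\one}$. If its bidegree is $(a,b)$, then $U^aDU^b$ contains a nonzero operator $sT^m$. By Proposition \ref{div}, $s\in U^d$ with $d=a+b+(n-2r)m$.

{\em Differentiation.} By (\ref{comm}), $U^a\rho(J)U^b$ is stable under multiplication by $V$ on both sides. Suppose it contains $U^js'T^{m'}$ with $s'\neq0$ of positive degree. By Proposition \ref{der} it then contains $U^{j+n-2r+1}(\partial s')T^{m'+1}$. After $d$ steps we obtain $U^{(n-2r+1)d}\,T^{m+d}$.\eop

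\section{Secant ideals and the case of odd $n$}

\begin{predl}\label{gen}
If $n\geq2r$, then $P_{r-1}=\Gamma_rA$. If $n=2r-1$, then $P_{r-1}=\Delta A$ with $\deg\Delta=n$. In both cases $\GK A/P_{r-1}=2r-2$.
\end{predl}

\pf The case $r=1$ is clear, so let $r\geq2$. Any $r-1$ coordinates are independent on $H_z$. Hence $F\in P_{r-1}$ if and only if $\rho(F)|_{H_z}$ has only exponents $\al\geq\one$. Proposition \ref{div} gives
$$I_z\subset P_{r-1}\,,\qquad P_{r-1}/I_z=\cC_{n-2r}\,T\,.$$

Let $n\geq2r$. In (\ref{Gam}) we may take $h=s_{p_1}\cdots s_{p_{n-2r}}\,\varphi(\sum x_i)$, with $\varphi$ of order two and suitable class. So $\rho(\Gamma_r)=U^{n-2r}T$ on $H_z$. Proposition \ref{bim}(a) and (\ref{comm}) give $P_{r-1}=\Gamma_rA+I_z$. Finally, $I_z$ is generated by its component of degree $r$, which lies in $\Gamma_r$.

Let $n=2r-1$. Then $I_z=0$, and $\cC_{-1}$ is generated by one element $\gamma$ of degree $r-1$. Define $\Delta$ by $\rho(\Delta)=\gamma T$.

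The Hilbert series of $A/P_{r-1}$ is $\mathcal H_0-t^r\mathcal H_{n-2r}$. By (\ref{hilb}) its leading term at $t=1$ is $\frac n{r-1}\binom{n-r}{r-2}(1-t)^{2-2r}$.\eop

\noindent\underline{\em Proof of Theorem \ref{T1}}: Only the last assertion remains. Let $1\leq r<n/2$, let $J\supsetneq P_r$ be an ideal, and write $\Gamma=\Gamma_r$.

Let $\pi:S^rE\to E$ be the sum map. The functions $h$ in (\ref{Gam}) are the sections of a line bundle $\cL$ on $S^rE$ of the type described in (A4). The products $h$ used above show that $\cL$ has no base points. The element $\bfe$ acts on $S^rE$ as the translation $\varsigma$ of all points by $(n-2r)\eta$. By (A4),
$$\hat\rho(\Gamma^m)=H^0(\cL_m)\,\bfe^m\,,\qquad\cL_m=\cL\otimes\varsigma^*\cL\otimes\ldots\otimes(\varsigma^{m-1})^*\cL\,.$$

{\em Step 1.} By Proposition \ref{bos}(c), some $D\in\hat\rho(J)$ has a nonzero coefficient at a power $\bfe^m$. The monomial $e^\al$ translates $u$ by $\eta(n\al-2|\al|\one)$. Since $n\neq2r$, these translations of $E^r$ are pairwise distinct.

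As in Proposition \ref{key}, the graph of $\varsigma^m$ in $S^rE\times S^rE$ is not contained in the correspondence of any other monomial of $D$. By (A4), for large $a$ some section of $(\varsigma^{-a})^*\cL_a\boxtimes\cL_a$ vanishes on the other correspondences but not on this graph. So $\hat\rho(\Gamma^a)D\hat\rho(\Gamma^a)$ contains a nonzero element $s\,\bfe^M$.

The function $s$ is symmetric and has the multipliers of $\cL_M$. By (\ref{rho}), its poles can only lie along $u_i-u_j\in\mZ\hbar+\Lambda$. For $r\geq2$, Proposition \ref{div} shows that $s$ has no poles on any $H_z$. Thus $s\in H^0(\cL_M)$.

{\em Step 2.} Let $\Sigma_m\subset S^rE$ be the common zero set of the sections $s'\in H^0(\cL_m)$ with $s'\bfe^m\in\hat\rho(J)$. Right multiplication by $\Gamma$ shows that the $\Sigma_m$ decrease. They stabilize at a closed set $\Sigma$, which is proper by Step 1. Left multiplication by $\Gamma$ gives $\varsigma(\Sigma)\subset\Sigma$.

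Suppose that $\Sigma\neq\emptyset$. Since $\varsigma$ induces a translation of infinite order on $E$, we get $\pi(\Sigma)=E$. For $r=1$ this is impossible. For $r\geq2$ choose $H_z$ on which $s\neq0$, and apply to $s$ the differentiation step of Proposition \ref{key}, with $a=b=0$. By (\ref{contr}), the resulting elements of $\hat\rho(J)$ have the form $s'\bfe^{m'}$ on all of $\mC^r$. On one fibre of $\pi$ their restrictions span a whole space $U^c$. This fibre misses $\Sigma$, a contradiction.

{\em Step 3.} So for some $m$ the sections $s'$ generate $\cL_m$. Apply (A4) to the kernel of their evaluation map. For large $a$ it shows that their products with $H^0((\varsigma^m)^*\cL_a)$ span $H^0(\cL_{m+a})$. Hence $\Gamma^{m+a}\subset J$, and $P_{r-1}^{m+a}=\Gamma^{m+a}A\subset J$.\eop

\noindent\underline{\em Proof of Theorem \ref{T2}}: Let $J\neq0$ be a graded ideal. Since $I_z=0$, Proposition \ref{key} gives $T^m\in U^a\rho(J)U^b$ with $a+b=m$. Both $\gamma^aU^a$ and $U^b\gamma^b$ lie in $\cC_0=\rho(A)$. Therefore $\gamma^aT^m\gamma^b\in\rho(J)$. At every label $T\gamma$ and $\gamma T$ span the same line, namely that of $\rho(\Delta)$. Hence $\Delta^m\in J$. Theorem \ref{T1} now gives the list of graded primes.

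It remains to check that $\Delta$ is central. The ideal $\Delta A$ is the smallest nonzero graded prime. So every graded automorphism or anti-automorphism preserves the line $\mC\Delta$. Write $f\Delta=\Delta\nu(f)$ for $f\in A_1$. The map $\nu$ commutes with the Heisenberg group of (A2), so it is a scalar $\zeta$. Commuting $\Delta$ with itself gives $\zeta^n=1$. The anti-automorphism of (A2) gives $\zeta^2=1$. Since $n$ is odd, $\zeta=1$.\eop

\section{Even $n$: the discrete series}\label{even}

Let $n=2r$. It is convenient to leave $\ell$ arbitrary and to put
$$z^*=\ell+(r-1)\hbar-z\,,\qquad\la=z-z^*\,.$$
In the normalization of (\ref{Cas}), $\la=2z$. The letters $V$ and $T$ preserve $\la$, and $U$ increases it by $\hbar$.

The space $\Gamma_r$ consists of the elements $\varphi(\sum x_i)\Pi_r$ with $\varphi\in\Theta_2(z+z^*)$. The element $C_z$ is the one with $\varphi(z)=\varphi(z^*)=0$. By Proposition \ref{bim}, $I_z=C_zA$ and $\GK A/I_z=n-1$. The algebra $A/I_z$ is a proper quotient of the domain $A/P_r$. So $\GK A/P_r=n$, which forces $P_r=0$.

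The shifts $e_i$ now preserve each $H_z$, and $\bfe$ acts trivially on functions. Hence $\hat\rho(\Gamma_r)=\{\varphi(\sum u_i)\,\bfe\}$ is central and generates a polynomial ring in two variables.

Fix $z$. Let $\mD$ be the skew Laurent ring in the $e_i$ over the meromorphic functions on $H_z$. Multiply operators of degree $d$ on the right by $S^d$. This turns $T$ into $\bfe$, and it turns $\cC_a$ at the label $(z,\ell)$ into a graded subspace $\cC_a(\la)\subset\mD$. Then
$$B_\la=\cC_0(\la)=A/C_zA$$
is a domain, and $\cC_a(\la)$ is a $(B_\la,B_{\la+a\hbar})$-bimodule. By Proposition \ref{gen}, $B_\la/\bfe B_\la=A/P_{r-1}$. Put $R_\la=B_\la[\bfe^{-1}]$.

\begin{predl}\label{mor}
The ideal $\cC_1\cC_{-1}$ of $B_\la$ contains $\bfe$ if $\la+\hbar\notin\Lambda$. The ideal $\cC_{-1}\cC_1$ of $B_\la$ contains $\bfe$ if $\la-\hbar\notin\Lambda$.
\end{predl}

\pf Let $W_\mu$ be the space of symmetric entire functions of $y$ with the multipliers of $w^\mu_p$. These multipliers do not depend on $p$. For a function $h$ of $r-1$ variables we have, on $H_z$,
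\begin{equation}\label{sY}
s_pY_h=\pm Y_{h\,w_p^z}\,,\qquad Y_hs_p=\pm Y_{h\,w_{p-\hbar}^{z-\hbar}}\,.
\end{equation}
Also $W_\mu W_{\mu'}\Pi_{r-1}\subset\Gamma_{r-1}$ when $\mu+\mu'=z+z^*-\hbar$. By Proposition \ref{bim}(c),
\begin{equation}\label{YW}
Y_h\in\cC_{-1,r-1}\qquad\hbox{for }h\in W_{z^*}\,.
\end{equation}

Let $\mu+\mu'=z+z^*+\hbar$ and $g\in\Theta_r(\mu')$. The kernel $K=g(x)\,w_p^{\mu'}(y)\,w^\mu_{x+\hbar}(y)$ lies in $\Theta_n(\ell)$ as a function of $x$. Apply (\ref{contr}) with $s=1$. The sum on its right side is computed by the residue theorem for the elliptic function
$$\frac{g(x)\,\vth(z-x+p-\mu')}{\vth(x-p)\,q_u(x)}\,.$$
The result is
\begin{equation}\label{ch}
\sum_jX_{f_j}Y_{h_j}=\pm\,g(p)\,\vth(z+\hbar-\mu)\,\vth(z-\mu')\,T\,.
\end{equation}
Now use (\ref{sY}) and (\ref{YW}) at the label following $V$, where $z$ and $z^*$ have both increased by $\hbar$.
\begin{itemize}
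\item For $(\mu,\mu')=(z^*,z+\hbar)$ the $Y_{h_j}$ lie in $U\cC_{-1}$. The theta factors in (\ref{ch}) are $\vth(\la+\hbar)\vth(-\hbar)$.
\item For $(\mu,\mu')=(z,z^*+\hbar)$ they lie in $\cC_{-1}U$. The theta factors are $\vth(\hbar)\vth(\la-\hbar)$.
\end{itemize}
It remains to choose $g(p)\neq0$.\eop

It follows that $\cC_1(\la)[\bfe^{-1}]$ is an invertible graded $(R_\la,R_{\la+\hbar})$-bimodule when $\la,\la+\hbar\notin\Lambda$.

\begin{predl}\label{simple}
{\rm(a)} If $\la\notin k\hbar+\Lambda$ for all integers $k\neq0$, then $R_\la$ has no proper nonzero graded ideals.

{\rm(b)} Every nonzero graded ideal of $R_{-\hbar}$ contains the ideal $J^\circ=\cC_1\cC_{-1}$ of $B_{-\hbar}$.
\end{predl}

\pf Let $J\neq0$ be a graded ideal of $B_\la$. Proposition \ref{key} gives $U^{a+b}\bfe^m\subset U^aJU^b$. Multiply by $\cC_{-1}^a$ on the left and by $\cC_{-1}^b$ on the right:
$$J\supset(\cC_{-1}^a\cC_1^a)\,(\cC_1^b\cC_{-1}^b)\,\bfe^m\,.$$
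Invert $\bfe$, and apply Proposition \ref{mor} repeatedly to the middle pair in each bracket. The first bracket becomes $R_\la$ if $\la-j\hbar\notin\Lambda$ for $1\leq j\leq a$. The second becomes $R_\la$ if $\la+j\hbar\notin\Lambda$ for $1\leq j\leq b$. This proves (a). For $\la=-\hbar$, only the outermost pair of the second bracket can remain. This proves (b).\eop

\begin{predl}\label{dom}
Let $\epsilon=Y_h$, where $h=1$ is regarded as a function of $r-1$ variables. Then $\epsilon\in\cC_{-2}(\hbar)$ and $J^\circ=\cC_2\,\epsilon$. The algebra $B_{-\hbar}/J^\circ$ is a domain of Gelfand--Kirillov dimension $n-3$, and $\bfe\notin J^\circ$. For $k\geq1$, the module $\cC_{k-1}/\cC_{k-1}J^\circ$ has rank $k$ over this domain.
\end{predl}

\pf At $\la=0$, formulae (\ref{sY}) and (\ref{YW}) give $U\epsilon\subset\cC_{-1,r-1}$. Both spaces have dimension $r$, so they are equal. Hence $\epsilon\in\cC_{-2}(\hbar)$ and $J^\circ=\sum_dU^2\epsilon V^d$.

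We check the assumptions of Proposition \ref{div} for $G=\epsilon$. At $\la=\hbar$ we have $\ell=2z-r\hbar$. We claim that $X_f\epsilon=\epsilon X_{f(\cdot-\hbar)}$ for $f\in\Theta_n(\ell)$. For $i\neq j$, the coefficient of $T_iTT_j^{-1}$ on each side is
$$\frac{f(u_i)}{\vth(u_i-u_j)\,\vth(u_i-u_j+\hbar)\prod_{l\neq i,j}\vth(u_i-u_l)\,\vth(u_l-u_j)}\,.$$
The coefficients of $T$ agree by the residue theorem for the elliptic function
$$f(x)\Big/\prod_l\vth(x-u_l)\,\vth(u_l-x-\hbar)\,.$$
Next, Proposition \ref{mor} at $\la=0$ gives $T\in U\epsilon\,\cC_1$. Right multiplication by an element of $\cC_1$ is a map of bundles. So a zero of the section $\epsilon$ would be a zero of $T$, and there are none.

It follows that $J^\circ=\cC_2\epsilon$. For each $j$ the operator $\epsilon$ has a term without $T_j$. Hence $D$ has nonnegative exponents whenever $D\epsilon$ does. Proposition \ref{div} now gives
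$$J^\circ=B_{-\hbar}\cap\mD\epsilon\,.$$
Since $\epsilon$ is not a monomial, it is not invertible in $\mD$. So $\bfe\notin J^\circ$.

Because $\epsilon V=V\epsilon$, the algebra $B_{-\hbar}/J^\circ$ acts by right multiplication on the left $\mD$-module $\mD/\mD\epsilon$. This action is faithful. Let $\mD'\subset\mD$ be the Ore domain generated by the functions and $e_1^{\pm1},\ldots,e_{r-1}^{\pm1}$. Then $\mD\epsilon=\mD(e_r^{-1}-\kappa)$ with $0\neq\kappa\in\mD'$. So $\mD/\mD\epsilon$ is the increasing union of the images of $\mD'e_r^{-j}$, each free of rank one over $\mD'$. Thus it is torsion-free of rank one, and its nonzero endomorphisms are injective. Therefore $B_{-\hbar}/J^\circ$ is a domain.

Finally, $\cC_{k-1}J^\circ=\cC_{k+1}\epsilon$. For $n=2r$ formula (\ref{hilb}) reads
$$\mathcal H_a=\sum_{j\geq1}\binom rj\binom{a-1}{j-1}(1-t)^{j-n}\,.$$
So the quotient has Hilbert series
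$$\mathcal H_{k-1}-t^{r-1}\mathcal H_{k+1}=k\binom{r+1}3(1-t)^{3-n}+O\big((1-t)^{4-n}\big)\,.$$
The case $k=1$ gives the dimension. The ratio of leading coefficients gives the rank.\eop

\begin{predl}\label{max}
Every graded ideal of $B_{-\hbar}$ that strictly contains $J^\circ$ contains a power of $\bfe$.
\end{predl}

\pf Let $J\subset A$ be the preimage of this ideal. By Proposition \ref{dom}, $\GK A/J\leq n-4$. This settles $n=4$, so let $r\geq3$.

Fix $p$, and let $\iota:A'=A^{[n-1]}\to A$ be the embedding attached to $\vth(x-p)$. We apply Section \ref{trans} to $A'$, with $r-1$ variables and the hyperplane $H_{z-p}$. Primes mark the objects that belong to $A'$. Note that $(n-1)-2(r-1)=1$. Put $\Gamma'=\Gamma'_{r-1}$.

{\em First, $\iota(I'_{z-p})\subset J$ at every position.} The generators of $I'_{z-p}$ are the elements $h'\Pi_{r-1}\in\Gamma'$ with $h'=\vth(\sigma+p-z)\,h$. Comparing classes gives $h\in W_{z^*-\hbar}$. Their images under $\iota$ are $w_p^z\,h\,\Pi_{r-1}$. By (\ref{sY}) and (\ref{YW}), these map into $U\cC_{-1}\subset J^\circ$.

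{\em Second, $J$ contains some power $\iota(\Gamma')^c$.} Let $J'=\iota^{-1}(J)$. By (\ref{hilb}), $\dim(A'/I'_{z-p})_d$ grows as $d^{n-4}$. On the other hand, $\dim(A'/J')_d\leq\dim(A/J)_d=O(d^{n-5})$. Hence $\rho'(J')\neq0$.

Proposition \ref{key} for $A'$ gives $U'^cT'^m\subset U'^a\rho'(J')U'^b$ with $c=a+b+m$. Here $U'T'=\rho'(\Gamma')$. Multiplying by $T'^a$ on the left and by $T'^b$ on the right, we get $\rho'(\Gamma'^c)\subset\rho'(J')$. By the first step, $\Gamma'^c\subset J'$ at some position.

{\em Third, $P_{r-1}\subset\iota(\Gamma')A$ at every position.} Write $F\in P_{r-1}$ as $\sum_b\iota(G_b)*y_b$, using (\ref{free}). For generic $u'\in\mC^{r-2}$, Proposition \ref{bos}(b) shows that $F$ vanishes in
$$M(q_{(u',p)})=\bigoplus_bM'(q_{u'})\otimes y_b\,.$$
So each $G_b$ vanishes in $M'(q_{u'})$. This means that $G_b\in P'_{r-2}$, and $P'_{r-2}=\Gamma'A'$ by Proposition \ref{gen}.

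Since $P_{r-1}$ is a two-sided ideal, the last two steps give $P_{r-1}^c\subset\iota(\Gamma')^cA\subset J$.\eop

\noindent\underline{\em Proof of Theorem \ref{T3}}: Let $P$ be a graded prime containing some $C_z$. If its image in $B_\la$ contains $\bfe$, then $P\supset P_{r-1}$, and Theorem \ref{T1} applies. Otherwise $P$ corresponds to a graded prime of $R_\la$. In the situation of Proposition \ref{simple}(a) we get $P=C_zA$.

In the remaining case $\la\in\pm k\hbar+\Lambda$ with $k\geq1$. Exchanging $z$ and $z^*$ preserves $C_zA$ and changes the sign of $\la$. We may also change $\ell$ by a period: multiplication by $\exp2\pi i(\sum x_j-d^2\eta)$ in degree $d$ is an isomorphism of the algebras (\ref{Q}) that preserves $I_z$. So we may assume that $\la=-k\hbar$.

By Propositions \ref{simple}--\ref{max}, $R_{-\hbar}$ has exactly one proper nonzero graded ideal, namely $J^\circ[\bfe^{-1}]$. By Proposition \ref{mor}, $\cC_{k-1}[\bfe^{-1}]$ is an invertible graded $(R_{-k\hbar},R_{-\hbar})$-bimodule. So $R_{-k\hbar}$ also has exactly one such ideal. Let $J_z$ be its preimage in $A$.

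The quotient of $R_{-k\hbar}$ by this ideal is the endomorphism ring of a progenerator over the noetherian domain $R_{-\hbar}/J^\circ[\bfe^{-1}]$. By Proposition \ref{dom} this progenerator has rank $k$. Hence the quotient is prime, of Goldie rank $k$ and dimension $n-3$. The same holds for $A/J_z$.

Finally, suppose that a graded prime $P\neq0$ contains no $C_z$. Choose a basis $C,C'$ of $\Gamma_r$, and let $\zeta=C'/C\in(A/P)[C^{-1}]$. All the elements $\zeta-c$, $c\in\mC$, are central and regular. Since $\hat\rho$ is injective, $P\subset C_zA$ for only finitely many $z\in E$. By Proposition \ref{simple}(a), $\zeta-c$ is then invertible for all but countably many $c$.

The algebra $(A/P)[C^{-1}]$ has countable dimension, so these inverses are linearly dependent. Then a nonzero polynomial in $\zeta$ vanishes. This is impossible, because its linear factors are regular.\eop

\section{Primitive ideals}

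\noindent\underline{\em Proof of Theorem \ref{T4}}: By (A5) it suffices to prove two statements: every rational prime is on the list, and every ideal on the list is a locally closed prime. Put $r=\lceil n/2\rceil$, so that $Z_{>0}A=P_{r-1}$. A rational prime $Q$ contains a maximal ideal $\mathfrak m$ of $Z$.

If $\mathfrak m=Z_{>0}$, then $Q=P_s$ for some $s$, by Theorem \ref{T1}. The same theorem shows that each $P_s$ is locally closed.

Let $\mathfrak m\neq Z_{>0}$. For odd $n$ put $P=0$ and $C=\Delta$. For even $n$ put $P=C_zA$, where $C_z\in\mathfrak m$, and let $C\in\Gamma_r$ map to $\bfe$. Then $\mathfrak mA=P+(C-c)A$ with $c\neq0$.

The algebra $A/P$ is a graded domain. So the filtered algebra $A/\mathfrak mA$ has associated graded algebra $A/P_{r-1}$, and it is therefore a domain. No nonzero multiple of $C-c$ in $A/P$ is homogeneous, so the graded core of $\mathfrak mA$ is $P$.

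By (A5), any prime strictly containing $\mathfrak mA$ has a strictly larger graded core. That core does not contain $C$. By Theorems \ref{T2} and \ref{T3} it can only be $J_z$. Hence $\mathfrak mA$ is locally closed, and it is maximal when $J_z$ does not exist.

It remains to describe the primes that contain $J_z$ but not $C$. The algebra $(A/J_z)[C^{-1}]$ is graded simple and has countable dimension. Its centre is a graded field with degree zero part $\mC$, and it contains $C$. So the centre is $\mC[v^{\pm1}]$, where $C$ is a power of $v$. By (A5) the nonzero primes of this algebra are the maximal ideals $(v-c')$, $c'\in\mC^*$. The zero ideal is not rational.

These maximal ideals form one orbit under rescaling, and on them $C$ takes every nonzero value. Their preimages in $A$ are maximal. The algebra $A/(J_z+(C-c)A)$ is a finite product of isomorphic copies of the corresponding simple quotients. Its associated graded algebra is $A/(J_z+CA)$, which has dimension $n-4$.\eop

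\section{Appendix: theta functions and quoted results}

\noindent{\bf (A1) Theta functions.} Let $\Lambda=\mZ+\tau\mZ$ with ${\rm Im}\,\tau>0$. Let $\vth$ be the odd Jacobi theta function, whose zeros are simple and form $\Lambda$. For $m\geq1$, $\Theta_m(\ell)$ is the $m$-dimensional space of entire functions with the multipliers of $\prod_{i=1}^m\vth(x-a_i)$, where $\sum a_i=\ell$. Every element of $\Theta_m(\ell)$ is a constant multiple of such a product. We call $m$ the order and $\ell$ the class.

A quotient of two functions of the same order and class is elliptic. The values at distinct points $u_1,\ldots,u_r$ of $E$ are independent functionals on $\Theta_m(\ell)$ if $r<m$, or if $r=m$ and $\sum u_i-\ell\notin\Lambda$.

\medskip\noindent{\bf (A2) Sklyanin algebras.} For $\eta$ of infinite order, (\ref{Q}) is the quadratic algebra $Q_{n,1}(E,\eta)$ \cite[\S2]{Od}, \cite{CKS1}. It is a noetherian, Auslander regular, Cohen--Macaulay domain of dimension $n$ \cite{TV}. The Heisenberg group of order $n^3$ acts on it by graded automorphisms, irreducibly in degree one. It also has a graded anti-automorphism \cite{OF,CKS1}.

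\medskip\noindent{\bf (A3) Dimension theory} \cite{Lev,LS}. Finitely generated graded modules over such an algebra have Hilbert polynomials. A module of Gelfand--Kirillov dimension $r$ and projective dimension at most $n-r$ has no nonzero submodule of smaller dimension. A proper quotient of a domain of finite Gelfand--Kirillov dimension has dimension smaller by at least one.

\medskip\noindent{\bf (A4) Line bundles on $S^rE$.} The sum map $\pi$ is a projective bundle. If $\mathcal D=p+S^{r-1}E$, then $\mathcal U=\pi_*\cO(\mathcal D)$ is stable of rank $r$ and degree one \cite{At}. Let $n>2r$ and $\cL=\cO((n-2r)\mathcal D)\otimes\pi^*N$ with $\deg N=2$. Then $\cL$ is ample, and $\pi_*\cL=S^{n-2r}\mathcal U\otimes N$ is semistable of slope $n/r>2$. Translates of $\cL$ have the same form.

For semistable bundles $\mathcal F,\mathcal F'$ on $E$ of slopes greater than $2$, the map
$$H^0(\mathcal F)\otimes H^0(\mathcal F')\to H^0(\mathcal F\otimes\mathcal F')$$
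is onto \cite{Bu}. Multiplication of symmetric powers of $\mathcal U$ is a split surjection. Hence products of sections of translates of $\cL$ span all sections of their tensor product.

We also use Fujita's vanishing theorem \cite[Thm.~1.4.35]{La}. Let $\cL$ be ample and $\mathcal F$ coherent on a projective variety. For all large $a$ and all $\mathcal N$ numerically equivalent to $\cL^a$, the sheaf $\mathcal F\otimes\mathcal N$ has no higher cohomology. By Castelnuovo--Mumford regularity it is also globally generated for large $a$.

\medskip\noindent{\bf (A5) Prime ideals} \cite[II.1--II.3, II.7]{BG}. A prime $Q$ is {\em rational} if the centre of the ring of fractions of the quotient by $Q$ is $\mC$. It is {\em locally closed} if it differs from the intersection of the primes strictly containing it. In a noetherian $\mC$-algebra of countable dimension, locally closed implies primitive, and primitive implies rational.

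In a noetherian $\mZ$-graded algebra, the largest graded ideal contained in a prime (its {\em graded core}) is prime. A chain of primes with the same graded core has at most two members. In a graded simple $\mZ$-graded ring every ideal is generated by its intersection with the centre.

\end{document}
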